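\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\ptr}{/\!/}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Hom}{Hom}

\title[The minimizing Sard property]{Most probable paths and the minimizing Sard property in metabelian groups and in step four}
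\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The equations for most probable paths of a developed process, like those for sub-Riemannian geodesics, can miss optimal paths that are singular points of the endpoint map. The minimizing Sard conjecture asserts that such paths reach only a null set. We prove it for all metabelian Lie groups, all Carnot groups of step at most four, Carnot groups of rank two and step at most six, and all bracket-generating real analytic connections with abelian structure group. The metric and the covariance may be arbitrary and smooth, and the exceptional set has Hausdorff codimension at least $1/2$. In particular, on these spaces the distance from a point for a complete sub-Riemannian metric is smooth on an open set of full measure. The proof requires no regularity of the singular minimizers.
\end{abstract}

\maketitle

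\section{Introduction}
When a Euclidean Brownian motion is developed onto a manifold, one can single out a most probable path between two points by minimizing the Onsager--Machlup energy of its anti-development. Grong and Sommer \cite{GS} define such \emph{development most probable paths} (dMPPs) for processes with drift, anisotropic covariance and degenerate noise, and derive differential equations for them. The derivation assumes that the path is a regular point of the endpoint map. For degenerate noise there are also singular paths, which can be optimal without solving the equations \cite{Mon}. Whether the equations find the most probable path to a typical endpoint therefore depends on the size of the set reached by singular optimal paths.

For isotropic noise without drift, dMPPs are sub-Riemannian length minimizers. The assertion that singular minimizers from a point reach a set of measure zero is then the \emph{minimizing Sard conjecture}; see \cite{RT}, \cite[Problem~III]{Agr14} and \cite{Rif}. We prove this assertion, for length minimizers and for dMPPs with horizontal drift, for the following bracket-generating distributions.
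\begin{enumerate}[$\bullet$]
\item Left-invariant distributions on metabelian Lie groups, of any rank and step.
\item Left-invariant distributions of any rank on nilpotent groups of step at most four, and those of rank two on nilpotent groups of step at most six.
\item Real analytic connections on principal bundles with abelian structure group.
\end{enumerate}
In dimension $d$, the exceptional set has Hausdorff dimension at most $d-\frac12$. The full statement is Theorem~\ref{th:main}. We do not settle the conjecture for all Carnot groups; the first step not fully covered is five.

The proof has two parts. Suppose that a minimizer has no normal Lagrange multiplier. Either the optimal cost decreases at a square root rate on an open cone at its endpoint, which can only happen on a small set, or the second variation in some cotangent direction has finite rank. The latter property does not involve the cost. For the distributions above, we show that it confines the final covector to countably many manifolds on which the Liouville form vanishes.

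\subsection{Related work}
For complete structures, the endpoints of singular minimizers form a nowhere dense set \cite{RT,Agr09}. Rifford \cite{Rif} proved that they form a null set for distributions of corank two and for generic structures. For Carnot groups of unrestricted rank the conjecture was known up to step three \cite{LMOPV}, where every minimizer is normal in a subgroup \cite{TY}. The stronger Sard property, which concerns all singular curves, is known for Carnot groups of step two \cite{LMOPV}, of rank two and step four, and of rank three and step three \cite{BV}. The closest earlier work is that of Le Donne, Lerario, Nalon, Paddeu and Rizzi \cite{LLNPR} on the Sard property for rank two distributions on metabelian Lie groups. For smooth distributions the stronger property is false, as shown by Lerario, Rizzi and Tiberio \cite{LRT}; see also \cite{WZ}.

We use several existing ideas. The second variation and the Goh condition are standard \cite{AS,ABB}. Combining second order variations with one-sided estimates on the cost to obtain statements almost everywhere is the approach of \cite{Rif}. Subanalytic and symplectic methods were applied to the Sard problem in \cite{BFPR,BPR}, and our calculus of isotropic sets is a countable version of the one in \cite[Chapter~VIII]{KS}.

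\subsection{Outline}
Section~\ref{sec:context} fixes the setting and reduces the problem to curves whose second variation has finite rank. Section~\ref{sec:isotropic} constructs the isotropic sets that will contain their covectors. The main result is stated and proved in Section~\ref{sec:main}, and Section~\ref{sec:examples} gives examples. A lemma on integration along absolutely continuous curves in singular sets is proved in Appendix~\ref{sec:primitives}.

\section{Development and singular curves}\label{sec:context}
This section contains the only part of the argument that uses optimality. No analyticity is assumed here.

\subsection{Most probable paths}
Let $M$ be a connected manifold of dimension $d$ with a base point $o$. Let $E\subseteq TM$ be a bracket-generating subbundle with a smooth inner product $g$. Fix a connection $\nabla$ whose parallel transport $\ptr_t$ preserves $(E,g)$, a smooth family $\Sigma_t$ of positive definite symmetric maps of $E_o$, and a smooth time-dependent section $u_t$ of $E$. These data define the process
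\[
dx_t=\ptr_t\Sigma_t^{1/2}\circ dB_t+u_t(x_t)\,dt,\qquad x_0=o,
\]
where $B_t$ is a Brownian motion in $E_o$.

Let $\HH$ be the Cameron--Martin space of $B_t$ on $[0,T]$, with $\|\omega\|^2=\int_0^T|\dot\omega_t|^2dt$. For $\omega$ in an open subset of $\HH$, the equation
\begin{equation}\label{dev}
\dot\gamma_t=\ptr_t\Sigma_t^{1/2}\dot\omega_t+u_t(\gamma_t),\qquad\gamma_0=o,
\end{equation}
has a solution on $[0,T]$, and the endpoint map $\Pi(\omega)=\gamma_T$ is smooth. The solutions are exactly the horizontal curves from $o$ with square integrable derivative. Put
\[
c(y)=\inf\{\tfrac12\|\omega\|^2:\Pi(\omega)=y\}.
\]

\begin{definition}
Let $\gamma$ solve \eqref{dev} and let $y=\Pi(\omega)$. We say that $\gamma$ is
\begin{enumerate}[\rm (a)]
\item a \emph{dMPP} if $\frac12\|\omega\|^2=c(y)$;
\item \emph{singular} if $d\Pi_\omega$ is not surjective, and \emph{regular} otherwise;
\item \emph{normal} if $\langle\omega,\cdot\rangle=\lambda\circ d\Pi_\omega$ for some $\lambda\in T_y^*M$;
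\item \emph{degenerate with covector} $\lambda\in T_y^*M\setminus\{0\}$ if, for a smooth function $\varphi$ with $d\varphi_y=\lambda$, the function $\varphi\circ\Pi$ has a critical point at $\omega$ whose Hessian has finite rank.
\end{enumerate}
\end{definition}

Changing $\varphi$ in (d) changes the Hessian by a form of rank at most $d$, so the choice is immaterial. A regular dMPP is normal and solves the system in \cite[Theorem~3.1]{GS}.

\subsection{The second variation at a singular minimizer}
We first dispose of the singular curves that are also normal.

\begin{lemma}\label{lem:normal}
The endpoints of curves that are both normal and singular form a set of Hausdorff dimension at most $d-1$.
\end{lemma}

\begin{proof}
On the orthonormal frame bundle of $E$, equation \eqref{dev} becomes a control system $\dot f=W_{0,t}(f)+\sum_j\dot\omega^j_tW_{j,t}(f)$; see \cite[Section~3.1]{GS}. Suppose $\gamma$ is normal. Pull $\lambda$ back to the frame bundle and transport it by the flow of this system, obtaining covectors $p_t$. Condition (c) reads $\dot\omega_t^j=p_t(W_{j,t})$. Hence $p_t$ is an integral curve of the smooth Hamiltonian $p(W_{0,t})+\frac12\sum_jp(W_{j,t})^2$.

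All normal curves thus belong to a smooth finite dimensional family $p_0\mapsto\omega(p_0)$. At the singular members, $p_0\mapsto\Pi(\omega(p_0))$ has rank at most $d-1$. A $C^\infty$ map sends the set where its rank is at most $d-1$ to a set of Hausdorff dimension at most $d-1$ \cite[Theorem~3.4.3]{Fed}.
\end{proof}

\begin{proposition}\label{prop:cone}
The endpoints of dMPPs that are neither normal nor degenerate form a set of Hausdorff dimension at most $d-\frac12$.
\end{proposition}

\begin{proof}
Let $\omega$ define such a path, and work in a chart around $y=\Pi(\omega)$ taken from a fixed countable atlas. Write $A=d\Pi_\omega$ and $N=\ker A$. Let
\[
Q:N\times N\to\R^d/A(\HH)
\]
be the symmetric bilinear map induced by $d^2\Pi_\omega$. The set of $v\in N$ for which $Q(v,\cdot)$ has maximal rank is open, non-empty and invariant under $v\mapsto-v$. Since the path is not normal, $\langle\omega,\cdot\rangle$ does not vanish on $N$. We can therefore choose such a $v$ with $\langle\omega,v\rangle<0$.

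We claim that $Q(v,\cdot)$ is surjective. Otherwise, take $\lambda\neq0$ annihilating $A(\HH)$ and the image of $Q(v,\cdot)$. Let $Q(v,w_1),\dots,Q(v,w_r)$ be a basis of that image, and put $N_0=\ker Q(v,\cdot)$. Suppose that $\lambda Q(v',w)\neq0$ for some $v'\in N$ and $w\in N_0$. For small $\varepsilon\ne0$, the $r+1$ vectors
\[
Q(v+\varepsilon v',w_1),\ \dots,\ Q(v+\varepsilon v',w_r),\qquad \varepsilon^{-1}Q(v+\varepsilon v',w)=Q(v',w)
\]
are then independent, contrary to maximality. So $\lambda\circ d^2\Pi_\omega$ vanishes on $N_0\times N_0$. As $N_0$ has finite codimension in $\HH$, this form has finite rank and the path is degenerate. This contradiction proves the claim.

Choose a $d$-dimensional subspace of $N\times\HH$ on which $(w,k)\mapsto d^2\Pi_\omega(v,w)+Ak$ is invertible. Near the origin of this subspace, consider
\[
\Psi_\varepsilon(w,k)=\varepsilon^{-2}\big(\Pi(\omega+\varepsilon(v+w)+\varepsilon^2k)-y\big).
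\]
This map extends smoothly to $\varepsilon=0$, with $\Psi_0(w,k)=\frac12d^2\Pi_\omega(v+w,v+w)+Ak$. Take a small ball around the origin on which $\langle\omega,v+w\rangle\le\frac12\langle\omega,v\rangle$. By the inverse function theorem, its images under $\Psi_\varepsilon$ contain a fixed non-empty open set for all small $\varepsilon$. The corresponding controls have energy at most $c(y)+\frac\varepsilon2\langle\omega,v\rangle+O(\varepsilon^2)$. Putting $\tau=\varepsilon^2$, we find $e\in\mathbb Q^d\setminus\{0\}$ and $m\in\mathbb N$ such that $c(y)\le m$ and
\begin{equation}\label{descent}
c(y+\tau e')\le c(y)-\frac{\sqrt\tau}{m}\qquad\text{for } |e'-e|\le\frac1m,\quad0<\tau\le\frac1m.
\end{equation}

There are countably many choices of the chart, $e$ and $m$. It is therefore enough to estimate a set $S$ of diameter at most $|e|/m$ whose points satisfy these inequalities with the same data. Cover $S$ by a grid of cubes of side $\delta$ with one axis along $e$. Suppose $n$ cubes in a column parallel to $e$ meet $S$, and let $L\geq m\sqrt d\,|e|$ be an integer. We can select at least $n/(L+1)$ points of $S$ in this column whose coordinates along $e$ increase successively by at least $L\delta$. Inequality \eqref{descent} applies to consecutive points, so $c$ decreases by at least $m^{-1}(L\delta/|e|)^{1/2}$ at each step. Since $0\le c\le m$ on $S$, we get $n\le C\delta^{-1/2}$. There are $O(\delta^{1-d})$ columns, so $S$ meets $O(\delta^{-(d-1/2)})$ cubes.
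\end{proof}

\subsection{Degenerate curves}
A \emph{Goh lift} of a horizontal curve $\gamma$ is an absolutely continuous curve $\lambda_t\in T^*_{\gamma_t}M$ that annihilates $E$ and all brackets of two sections of $E$, and satisfies
\begin{equation}\label{adjoint}
\frac{d}{dt}\lambda_t(Z)=\lambda_t([X,Z])
\end{equation}
almost everywhere, for every vector field $Z$. Here $X$ is any section of $E$ with $X(\gamma_t)=\dot\gamma_t$. The choice does not matter, because $\lambda_t$ annihilates $E$. We allow the zero lift.

Let $X_1,\dots,X_m$ be sections spanning $E$ near $\gamma$, and write $\dot\gamma_t=\sum_iz_t^iX_i(\gamma_t)$ with $z\in L^2$. The anti-development $\omega$ depends smoothly on $z$. The pull-back of a form of finite rank has finite rank, so for a degenerate curve property (d) also holds with $z$ as the variable. We use this in the next two proofs.

\begin{lemma}\label{lem:goh}
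A curve that is degenerate with covector $\lambda$ has a Goh lift with $\lambda_T=\lambda$.
\end{lemma}

\begin{proof}
Take the $X_i$ with compact support, and let $P_t$ be the flow of $\sum_iz^i_tX_i$. Put
\[
Y_{i,t}=(P_t^{-1})_*X_i,\qquad\psi=\varphi\circ P_T,\qquad\lambda_t=(P_t^{-1})^*d\psi_o .
\]
Then $\lambda_t$ satisfies \eqref{adjoint} with $X=\sum_i z_t^iX_i$. By variation of constants, the value of $\varphi$ at the endpoint of the control $z+v$ is
\[
\psi(o)+\sum_i\int_0^Tv^i_t\,Y_{i,t}\psi(o)\,dt+\sum_{i,j}\iint_{s<t}v^i_sv^j_t\,Y_{i,s}Y_{j,t}\psi(o)\,ds\,dt+O(\|v\|^3).
\]
The linear term vanishes, so $\lambda_t$ annihilates $E$.

The Hessian is the symmetric integral operator with kernel $Y_{i,s}Y_{j,t}\psi(o)$ for $s<t$ and $Y_{j,t}Y_{i,s}\psi(o)$ for $s>t$. It maps $L^2$ into continuous functions. Since it has finite rank, its kernel agrees almost everywhere with a finite sum of products of continuous eigenfunctions. The kernel therefore has no jump across the diagonal. That jump is $[Y_{i,t},Y_{j,t}]\psi(o)=\lambda_t([X_i,X_j])$.
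\end{proof}

On a homogeneous space we can say more. Let $G$ be a connected Lie group whose Lie algebra $\fg$ is generated by a subspace $\fe$. Let $M=K\backslash G$ for a closed subgroup $K$, and suppose that $E$ is the projection of the left-invariant distribution defined by $\fe$. After conjugating $K$, we may assume that $o$ is the coset of $1$. A horizontal curve lifts to a solution of $\dot{\hat\gamma}_t=\hat\gamma_t\cdot z_t$, $\hat\gamma_0=1$, with $z_t\in\fe$. The pull-back of $\lambda\in T^*_{\gamma_T}M$ to $\hat\gamma_T$ is the right translate of some $\ell\in\fg^*$ annihilating the Lie algebra of $K$. For an interval $I$, define
\[
D_I=\spn\{\Ad_{\hat\gamma_t}X:t\in I,\ X\in\fe\}.
\]

\begin{lemma}\label{lem:partition}
If $\gamma$ is degenerate with covector $\lambda$, then $\ell$ annihilates $D_{[0,T]}$. Moreover, $[0,T]$ can be divided into finitely many intervals $I$ such that $\ell([D_I,D_I])=0$.
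\end{lemma}

\begin{proof}
Write $\hat v_t=\Ad_{\hat\gamma_t}v_t$. The control $z+v$ has endpoint $k_T\hat\gamma_T$, where $\dot k_t=k_t\cdot\hat v_t$ and $k_0=1$. We have
\[
\log k_T=\int_0^T\hat v_t\,dt+\frac12\iint_{s<t}[\hat v_s,\hat v_t]\,ds\,dt+O(\|v\|^3).
\]
This gives the first assertion. It also shows that the Hessian differs by a form of finite rank from
\[
q(v,v)=\iint_{s<t}\ell([\hat v_s,\hat v_t])\,ds\,dt.
\]
Thus the symmetric bilinear form $q$ has finite rank.

Fix $t_0<T$. The spaces $D_{[t_0,t_0+\varepsilon]}$ are equal to a fixed space $D$ for all small $\varepsilon>0$. By continuity and finite dimensionality, $(t_0,t_0+\varepsilon)$ then contains a compact interval $I$ with non-empty interior and $D_I=D$. Choose disjoint intervals $I_1,I_2,\dots$ of this kind, each to the left of its predecessor. Given $A,A'\in D$, take $v_k$ supported in $I_{2k}$ and $w_l$ supported in $I_{2l-1}$ with $\int\hat v_k=A$ and $\int\hat w_l=A'$. Then
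\[
q(v_k,w_l)=\begin{cases}\phantom{-}\frac12\ell([A,A']),&k\ge l,\\-\frac12\ell([A,A']),&k<l.\end{cases}
\]
This matrix has infinite rank unless $\ell([A,A'])=0$. Hence $\ell([D,D])=0$. The same argument applies to the left of each $t_0>0$, and compactness gives the subdivision.
\end{proof}

\section{Isotropic sets of covectors}\label{sec:isotropic}
We now develop a way of bounding the set of endpoints of a family of curves without parametrizing the curves. The metric plays no role in this section.

\subsection{Definition and basic operations}
Analytic will mean real analytic, and all manifolds are second countable. An \emph{analytic set} is a set that, near each of its points, is the common zero set of finitely many analytic functions. We use the following standard facts; see \cite{BM}.
\begin{enumerate}[\rm (F1)]
\item An analytic set is locally connected and is a countable union of analytic submanifolds. These may be chosen so that a given analytic map has constant rank on each.
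\item Compact subanalytic sets are stable under finite unions, intersections and analytic images. Such a set of dimension $e$ is an $e$-dimensional analytic submanifold outside a compact subanalytic subset of smaller dimension.
\item Every compact subanalytic set is the image of a compact analytic manifold under an analytic map (Hironaka's uniformization theorem).
\end{enumerate}

\begin{definition}
Let $\Theta$ be an analytic one-form on an analytic manifold $X$. A subset of $X$ is \emph{isotropic} for $\Theta$ if it is covered by the images of countably many analytic maps $\psi$, defined on analytic manifolds, with $\psi^*\Theta=0$.
\end{definition}

On a cotangent bundle we always use the Liouville form $\vartheta$. Countable unions of isotropic sets are isotropic, and a product of isotropic sets is isotropic for the sum of the forms.

\begin{lemma}\label{lem:calculus}
\begin{enumerate}[\rm (a)]
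\item Let $F:Y\to X$ and $F':Y\to X'$ be analytic maps, and let $Y_0\subseteq Y$ be an analytic set. Suppose that $F^*\Theta$ and $F'^*\Theta'$ have the same pull-back under every analytic map with values in $Y_0$. If $S$ is isotropic for $\Theta$, then $F'(Y_0\cap F^{-1}(S))$ is isotropic for $\Theta'$.
\item Let $M$ and $E$ be analytic. An isotropic set of non-zero covectors annihilating $E$ projects to a subset of $M$ of Hausdorff dimension at most $d-2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) For each map $\psi$ in a cover of $S$, decompose the analytic set $\{(y,q):y\in Y_0,\ F(y)=\psi(q)\}$ by (F1). On each piece, the pull-back of $\Theta'$ equals that of $\psi^*\Theta=0$.

(b) By (F1), we may assume that each covering map $\psi$ takes values in the non-zero covectors annihilating $E$, and that its projection to $M$ has constant rank. Locally the image of this projection is a submanifold, and $\psi^*\vartheta=0$ says that the values of $\psi$ are conormal to it. The rank is thus less than $d$. If it were $d-1$, then $E$ would be tangent to a hypersurface at each of its points, which is impossible for a bracket-generating distribution.
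\end{proof}

We will also use (a) with $X$ a point. It then says that $F'(Y_0)$ is isotropic if $F'^*\Theta'$ vanishes on every analytic family in $Y_0$.

\subsection{Abelian symmetries}
The next lemma is what allows us to handle curves that switch infinitely often between the strata of a singular set. Its proof is in Appendix~\ref{sec:primitives}.

\begin{lemma}\label{lem:primitive}
Let $P$ be a compact analytic manifold, let $\pi:P\to\R^k$ be analytic, and put $Z=\pi(P)$. Let $\alpha$ be an analytic one-form near $Z$ such that $\pi^*\alpha$ is closed. Every point of $Z$ has a neighborhood $U$ in $Z$ with a continuous function $\phi:U\to\R$ such that
\[
\int_\sigma\alpha=\phi(\sigma_1)-\phi(\sigma_0)
\]
for every absolutely continuous curve $\sigma:[0,1]\to U$.
\end{lemma}

Let $V$ be a finite dimensional vector space, and let $\eta$ be a $V$-valued analytic one-form on an open set $O\subseteq\R^k$. For $\xi\in V^*$, let $Z_\xi$ be the set of points at which the two-form $\xi\circ d\eta$ vanishes.

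\begin{proposition}\label{prop:periods}
Let $R$ be the set of all
\[
(x_0,x_1,\xi,v)=\Big(\sigma_0,\sigma_1,\xi,\int_\sigma\eta\Big)\in O\times O\times V^*\times V,
\]
where $\sigma:[0,1]\to Z_\xi$ is absolutely continuous. Then $R$ is isotropic for
\[
\Theta=\xi(dv-x_1^*\eta+x_0^*\eta).
\]
\end{proposition}

\begin{proof}
By countability, we may restrict to curves in a fixed finite union $C\subseteq O$ of closed balls, and to $\xi$ in a compact subanalytic set $Y$. We use induction on $e=\dim Y$, the case of empty $Y$ being trivial.

\emph{Step 1: Uniformization.} By (F3), there are a compact analytic manifold $P$ and an analytic surjection
\[
(\pi,\rho):P\to\{(x,\xi)\in C\times Y:x\in Z_\xi\}.
\]
Let $Y'$ be the union of the exceptional subset of $Y$ from (F2) and the image under $\rho$ of $\{\rank d\rho<e\}$. It is compact and subanalytic, and has dimension less than $e$. The induction hypothesis covers $\xi\in Y'$. The remaining set $\Xi=Y\setminus Y'$ is an analytic manifold, and $\rho:\rho^{-1}(\Xi)\to\Xi$ is a submersion. Its fibers $P_\xi$ are compact analytic manifolds with $\pi(P_\xi)=Z_\xi\cap C$.

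The scalar two-form $\langle\rho,\pi^*d\eta\rangle$ vanishes identically on $P$. Its exterior derivative gives $\langle d\rho\wedge\pi^*d\eta\rangle=0$. Evaluating on an arbitrary vector and two vectors tangent to $P_\xi$, we conclude that
\begin{equation}\label{closed}
\pi^*(\xi'\circ\eta)\text{ is closed on }P_\xi\quad\text{for every }\xi'\in L_\xi:=\R\xi+T_\xi\Xi.
\end{equation}

\emph{Step 2: Finite chains.} Choose a countable basis of $\rho^{-1}(\Xi)$ consisting of analytic product charts $\Xi'\times\text{(ball)}$ in which $\rho$ is the first projection. A \emph{link over} $\xi$ is a straight segment in $\{\xi\}\times\text{(ball)}$ in one of these charts. A \emph{chain} is a finite sequence of links over the same $\xi$ whose images under $\pi$ join to form a path in $Z_\xi$.

For a fixed sequence of charts, the chains form an analytic set, with the ends of the links as coordinates. The endpoints $x_0,x_1$ of the path and the integral $w$ of $\eta$ along it are analytic in these coordinates. For the image $\beta$ of each link, the first variation formula is
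\[
\delta\int_\beta\eta=\eta(\delta\beta_1)-\eta(\delta\beta_0)+\int_0^1d\eta(\delta\beta_t,\dot\beta_t)\,dt.
\]
The last term is annihilated by $\xi$. Summing over the links, we see that $\xi(dw-x_1^*\eta+x_0^*\eta)$ vanishes on every analytic family of chains.

Let also $n\in V$ vary subject to the analytic condition that $L_\xi$ annihilates $n$. Then $\xi(dn)=d(\xi(n))-d\xi(n)=0$. By Lemma~\ref{lem:calculus}(a), the set of all $(x_0,x_1,\xi,w+n)$ obtained in this way is isotropic.

\emph{Step 3: Replacing a curve by a chain.} Fix $\xi\in\Xi$ and $x\in Z_\xi\cap C$. By \eqref{closed}, we can apply Lemma~\ref{lem:primitive} to $P_\xi$ and the forms $\xi'\circ\eta$, with $\xi'$ in a basis of $L_\xi$. We obtain a neighborhood $U$ of $x$ in $Z_\xi\cap C$ in which the integrals of these forms depend only on the endpoints.

Cover the fiber $P_\xi\cap\pi^{-1}(x)$ by charts that meet it and whose slices over $\xi$ are mapped into $U$. By compactness of $P_\xi$, these slices cover the preimage of a smaller neighborhood $U'$. Each point of $U'$ is then joined to $x$ by the image of a link that stays in $U$.

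Now let $\sigma$ be any absolutely continuous curve in $Z_\xi\cap C$. Divide it into finitely many pieces, each in such a set $U'$, and replace each piece by two links. The resulting chain has the same endpoints as $\sigma$, and $n=\int_\sigma\eta-w$ is annihilated by $L_\xi$. Thus the point of $R$ defined by $\sigma$ belongs to the isotropic set of Step~2.
\end{proof}

Consider the following assumption.
\begin{equation}\tag{A}\label{A}
\parbox{0.85\linewidth}{$M$ and $E$ are analytic. Near each point there are commuting, pointwise independent analytic vector fields $Z_1,\dots,Z_p$ whose local flows preserve $E$ and which satisfy $E+\spn\{Z_1,\dots,Z_p\}=TM$.}
\end{equation}

\begin{proposition}\label{prop:goh}
Under \eqref{A}, the final values of all Goh lifts of horizontal curves from $o$ form an isotropic subset of $T^*M$.
\end{proposition}

\begin{proof}
Choose local coordinates $(x,v)$, with $v\in V=\R^p$, such that $Z_a=\partial/\partial v_a$. Then $E$ has a local frame
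\[
\partial_{x_i}+a_i(x),\qquad b_j(x),
\]
where the analytic functions $a_i,b_j$ take values in $V$. Introduce one extra variable $s_j$ for each $b_j$, and put
\[
\eta=\sum_ia_i\,dx_i+\sum_jb_j\,ds_j.
\]
A horizontal curve in the chart determines an absolutely continuous curve $\sigma=(x,s)$ such that the increment of $v$ is $\int_\sigma\eta$.

A Goh lift has the form $\lambda_t=\xi\circ(dv-\sum_ia_idx_i)$, with $\xi(b_j(x_t))=0$. By \eqref{adjoint} with $Z=Z_a$, the covector $\xi$ is constant. The brackets of the frame are $\partial_ia_{i'}-\partial_{i'}a_i$ and $\partial_ib_j$, which are the components of $d\eta$. The Goh condition therefore says that $\sigma$ lies in $Z_\xi$.

On the analytic set where $\xi(b_j)=0$ at both endpoints, the form $\Theta$ of Proposition~\ref{prop:periods} is the pull-back of $\vartheta_{\rm final}-\vartheta_{\rm initial}$. By Lemma~\ref{lem:calculus}(a), the pairs of initial and final covectors of Goh lifts in this chart form an isotropic set for $\vartheta_{\rm final}-\vartheta_{\rm initial}$.

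Cover $M$ by countably many such charts. Every Goh lift is a finite concatenation of lifts in these charts. The sum of the corresponding forms telescopes, and $\vartheta$ vanishes on $T_o^*M$. Another application of Lemma~\ref{lem:calculus}(a) completes the proof.
\end{proof}

\subsection{Nilpotent groups}
For a Lie algebra $\fh$, write
\[
\fh^2=[\fh,\fh],\qquad\fh^{j+1}=[\fh,\fh^j],\qquad\fh''=[\fh^2,\fh^2].
\]
It is \emph{metabelian} if $\fh''=0$. A left-invariant bracket-generating distribution on a metabelian Lie group satisfies \eqref{A}: take for $Z_a$ the right-invariant fields of a basis of $\fh^2$.

Let $G$ be simply connected and nilpotent. In the right trivialization $T^*G=G\times\fg^*$, the Liouville form at $(h,\ell)$ is $\ell(dh\,h^{-1})$. An \emph{arc} consists of a curve $h_t$, $t\in[a,b]$, and a covector $\ell\in\fg^*$ such that
\[
\dot h_t=h_t\cdot z_t,\quad z\in L^2([a,b],\fe),\quad h_a=1,\qquad\ell(\Ad_{h_t}\fe)=0\text{ for all }t.
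\]
Its \emph{end} is $(h_b,\ell)$. Put $x_t=\int_a^tz_s\,ds$. Let $\fu\subseteq\fe$ be the span of the $x_t$, and let $\fh$ be the subalgebra generated by $\fu$.

If an arc is divided in two, and its second part is translated to start at $1$, the parts have ends $(h,\ell)$ and $(h',\ell\circ\Ad_h)$, while the whole arc has end $(hh',\ell)$. We have
\begin{equation}\label{product}
\ell\big(d(hh')(hh')^{-1}\big)=\ell(dh\,h^{-1})+(\ell\circ\Ad_h)(dh'\,h'^{-1}).
\end{equation}
By Lemma~\ref{lem:calculus}(a), if the ends of a class of arcs form an isotropic set, then so do the ends of their finite concatenations.

\begin{lemma}\label{lem:metabelian}
The ends of arcs for which $\ell(\fh'')=0$ and $\ell(\Ad_{h_t}[\fu,\fu])=0$ for all $t$ form an isotropic set.
\end{lemma}

\begin{proof}
Fix $r=\dim\fu$, which we may take to be positive. Let $F$ be the free nilpotent group on $\R^r$ of the same step as $G$, with Lie algebra $\ff$. Each $\iota\in\Hom(\R^r,\fe)$ induces a homomorphism $\Phi_\iota:F\to G$, depending analytically on $\iota$.

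Given an arc, choose $\iota$ with image $\fu$ and lift $h_t$ to a horizontal curve in $F$, with endpoint $f$. Then $h_b=\Phi_\iota(f)$. The triple $(\iota,f,\ell)$ satisfies two analytic conditions.
\begin{enumerate}[\rm (i)]
\item The covector $\bar\ell=\ell\circ d\Phi_\iota$ annihilates $\ff''$.
\item The form $\ell(d\Phi_\iota(f)\,\Phi_\iota(f)^{-1})$ vanishes on variations of $\iota$ with $f$ fixed.
\end{enumerate}
The first is the assumption on $\fh''$. The second holds because varying $\iota$ varies the control within $\fe$, so the right-trivialized derivative of the endpoint lies in the span of the $\Ad_{h_t}\fe$.

Let $\bar f$ be the image of $f$ in the metabelian group $F/\exp\ff''$. On the analytic set defined by (i) and (ii), with $h=\Phi_\iota(f)$, we have
\[
\ell(dh\,h^{-1})=\bar\ell(d\bar f\,\bar f^{-1}).
\]
For the triple of an arc, the right translates of $\bar\ell$ give a Goh lift of the projected curve in $F/\exp\ff''$. The pairs $(\bar f,\bar\ell)$ therefore form an isotropic set by Proposition~\ref{prop:goh}. Now apply Lemma~\ref{lem:calculus}(a).
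\end{proof}

The last lemma of this section is needed only in rank two.

\begin{lemma}\label{lem:algebraic}
The ends of arcs for which $x_t$ stays in a real algebraic set of dimension at most one form an isotropic set.
\end{lemma}

\begin{proof}
Call the algebraic set $Z$. A point $p\in Z$ has a neighborhood $U$ in $Z$ consisting of finitely many half-branches that meet only at $p$. Each is smooth away from $p$ and has an injective Nash (analytic and semialgebraic) parametrization up to $p$; see \cite[Proposition~8.1.13 and Section~9.5]{BCR}. Define a continuous map $\kappa:U\to G$ by lifting each half-branch horizontally, with $\kappa(p)=1$.

On a time interval where $x_t\in U$, the continuous curve $h_t\kappa(x_t)^{-1}$ is locally constant at the times when $x_t\neq p$. At the remaining times it equals $h_t$, whose derivative vanishes at almost all of those times. Its image thus has zero one-dimensional Hausdorff measure, so it is constant. We may consequently replace $x_t$ on this interval by the injective path in $U$ with the same endpoints. The lift of the new path has the same endpoints as before and lies in the image of the old lift. In particular, it is again an arc for $\ell$.

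By \eqref{product}, it remains to treat short arcs for which $x_t$ is Nash. By the Artin--Mazur theorem \cite[Theorem~8.4.4]{BCR}, a Nash curve is locally a coordinate projection of a solution $y(t)$ of a polynomial system $P(t,y)=0$ with $\partial_yP$ invertible. For a fixed degree and number of unknowns, such solutions are parametrized by an analytic manifold, with coordinates given by the coefficients of $P$, the initial point and the final time. The endpoint $h(q)$ of the horizontal lift is analytic in this parameter $q$. For an arc, $(q,\ell)$ belongs to the analytic set where $\ell(dh_q\,h(q)^{-1})=0$. The image of this set in $G\times\fg^*$ is isotropic by Lemma~\ref{lem:calculus}(a), and there are countably many such families.
\end{proof}

\section{Most probable paths to almost every endpoint}\label{sec:main}
We can now combine the two previous sections. Besides \eqref{A}, we consider two assumptions in which $M=K\backslash G$ for a connected nilpotent Lie group $G$, and the subbundle $E$ is induced by a generating subspace $\fe\subseteq\fg$:
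\begin{align}
&[\fg^2,\fg^3]=0,\tag{B}\label{B}\\
&\dim\fe=2\quad\text{and}\quad[\fg^2,\fg'']=0.\tag{C}\label{C}
\end{align}
Condition \eqref{B} holds whenever the step is at most four. A Lie algebra with two generators has $\fg''\subseteq\fg^5$, so in rank two \eqref{C} holds whenever the step is at most six.

\begin{theorem}\label{th:main}
Assume that $(M,E)$ satisfies \eqref{A}, \eqref{B} or \eqref{C}. For every base point $o$ and all smooth data $g$, $\nabla$, $\Sigma_t$, $u_t$ as in Section~\ref{sec:context}, the endpoints of singular dMPPs form a set of Hausdorff dimension at most $d-\frac12$. In particular, for almost every $y\in M$, every dMPP from $o$ to $y$ is regular and normal.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:normal} and Proposition~\ref{prop:cone}, we need only consider degenerate curves. Their covectors are non-zero and annihilate $E$. By Lemma~\ref{lem:calculus}(b), it is enough to show that these covectors form an isotropic set. Under \eqref{A}, this follows from Lemma~\ref{lem:goh} and Proposition~\ref{prop:goh}.

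Assume \eqref{B} or \eqref{C}. We may take $G$ simply connected. By Lemma~\ref{lem:partition}, the lift of a degenerate curve is a finite concatenation of arcs $(h_t,\ell)$ satisfying
\begin{equation}\label{iso}
\ell([\Ad_{h_s}X,\Ad_{h_t}Y])=0\qquad\text{for all }s,t\text{ and }X,Y\in\fe.
\end{equation}
We show that each of these arcs is covered by Lemma~\ref{lem:metabelian} or Lemma~\ref{lem:algebraic}. Taking $s=t$ in \eqref{iso} gives $\ell(\Ad_{h_t}[\fu,\fu])=0$. Let
\[
D=\spn\{\Ad_{h_t}X:t\in[a,b],\ X\in\fu\}\subseteq\fh.
\]
Suppose there is a subspace $\mathfrak c\subseteq\fh^2$ such that
\begin{equation}\label{complement}
D+\mathfrak c=\fh,\qquad[\fh^2,\mathfrak c]=0.
\end{equation}
Then $\fh^2=(D\cap\fh^2)+\mathfrak c$, and hence $\fh''\subseteq[D,D]$. By \eqref{iso} we get $\ell(\fh'')=0$, so Lemma~\ref{lem:metabelian} applies.

Under \eqref{B} we can take $\mathfrak c=\fh^3$. Indeed, for $X\in\fu$,
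\[
\Ad_{h_t}X\equiv X+[x_t,X]\pmod{\fh^3}.
\]
The $x_t$ span $\fu$, so $D+\fh^3=\fu+[\fu,\fu]+\fh^3=\fh$.

Under \eqref{C}, condition \eqref{complement} holds with $\mathfrak c=\fh''$ unless there is a non-zero $\mu\in\fh^*$ annihilating $D+\fh''$. In that case $\fu$ has dimension two. Take a basis $X_1,X_2$ and define a polynomial on $\fu$ by
\[
p(x)=\mu\big(e^{\ad x}[X_1,X_2]\big).
\]
The operators $\ad X_1$ and $\ad X_2$ commute on $\fh^2/\fh''$, and their products applied to $[X_1,X_2]$ span this quotient. Since $\mu\ne0$ annihilates $\fu$, it follows that $p$ is not identically zero. Commutativity also gives $p(x_t)=\mu(\Ad_{h_t}[X_1,X_2])$. Differentiating $\mu(\Ad_{h_t}X_i)=0$ for $i=1,2$, we obtain
\[
p(x_t)\,\dot x_t=0\quad\text{almost everywhere}.
\]
Thus $x_t$ is constant on each component of the open set where $p(x_t)\neq0$. The curve $x_t$ is continuous and not constant, so this open set is empty. The curve lies in $\{p=0\}$, and Lemma~\ref{lem:algebraic} applies.

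By \eqref{product}, the ends of the lifted degenerate curves form an isotropic subset of $G\times\fg^*$. They lie in $G\times\mathfrak k^\perp$, where $\mathfrak k$ is the Lie algebra of $K$. The natural map $G\times\mathfrak k^\perp\to T^*M$ pulls $\vartheta$ back to $\ell(dh\,h^{-1})$. Lemma~\ref{lem:calculus}(a) now shows that the covectors of degenerate curves form an isotropic subset of $T^*M$.
\end{proof}

\begin{remark}
In step five, \eqref{iso} controls the brackets of $\fh^2$ with the part of $\fh^3$ seen by $D$, but need not control all of $[\fh^2,\fh^3]$. This is where the proof stops for general rank.
\end{remark}

\begin{remark}
If $E$ has rank two, every non-constant singular curve has a non-zero Goh lift; see \cite[Chapter~12]{ABB}. Under \eqref{A}, Proposition~\ref{prop:goh} and Lemma~\ref{lem:calculus}(b) then bound the dimension of the endpoints of all singular curves by $d-2$. This includes the Sard property for rank two metabelian groups, which is due to \cite{LLNPR}.
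\end{remark}

\section{Examples}\label{sec:examples}
We close with what Theorem~\ref{th:main} gives in some specific geometries.

\subsection{The sub-Riemannian distance}
Take $\Sigma_t=\mathrm{id}$, $u_t=0$ and $T=1$. The dMPPs are then the length minimizers of constant speed, and $2c$ is the squared distance from $o$. Here Theorem~\ref{th:main} gives the minimizing Sard conjecture, along with a bound on the cut locus.

\begin{corollary}\label{cor:cut}
Let $(M,E,g)$ be complete and satisfy \eqref{A}, \eqref{B} or \eqref{C}. Outside a closed set of Hausdorff dimension at most $d-\frac12$, the distance from $o$ is smooth, and each point is joined to $o$ by a unique minimizer, which is regular.
\end{corollary}

\begin{proof}
Remove $o$, the endpoints of singular minimizers, and the critical values of the exponential map $\exp_o:T_o^*M\to M$. The critical values have dimension at most $d-1$.

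Cover the regular points of $\exp_o$ by countably many open sets on which it is a diffeomorphism. On each image, the energy of the corresponding geodesic is a smooth function $c_i$, and $dc_i$ is the final covector of that geodesic. If a remaining point has two minimizers, then $c_i=c_j$ and $dc_i\neq dc_j$ there for some $i,j$. Such points lie in countably many hypersurfaces, which we also remove.

Every point that is left has a unique minimizer, which is regular and has a non-conjugate endpoint. The points with this property form an open set on which $c$ is smooth; see \cite{Agr09} and \cite[Chapter~11]{ABB}.
\end{proof}

\subsection{Lie groups and signatures}
Assumption \eqref{A} holds on any connected Lie group for which $\fe+\mathfrak a=\fg$ with $\mathfrak a$ an abelian ideal. Besides all metabelian groups, such as the jet groups of arbitrary order, this covers the Euclidean motion groups when $\fe$ projects onto the rotations.

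The free nilpotent group of step four on $\R^r$ satisfies \eqref{B} for every $r$. Its developed Brownian motion is the Stratonovich signature of $B_t$ truncated at level four, which has a density by H\"ormander's theorem. By Corollary~\ref{cor:cut}, there is almost surely a unique path of least energy with the same truncated signature as the Brownian path. That path solves the Hamiltonian geodesic equation and is real analytic. For planar Brownian motion, \eqref{C} gives the same conclusion up to level six.

\subsection{Abelian connections}
The horizontal bundle of a bracket-generating analytic connection with abelian structure group satisfies \eqref{A}, whatever the dimensions of the base and the group. The set where a component of the curvature vanishes may be arbitrarily singular. Distributions of this type carry minimizers that are not normal \cite{Mon}, and even minimizers that are not smooth \cite{CJM}. By Theorem~\ref{th:main}, the equations of \cite{GS} nevertheless hold for every most probable path to almost every endpoint.

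\appendix
\section{Primitives on singular sets}\label{sec:primitives}
We prove Lemma~\ref{lem:primitive} by first constructing $\phi$ and then establishing the chain rule along absolutely continuous curves.

\begin{proof}[Proof of Lemma~\ref{lem:primitive}]
Fix $x\in Z$ and put $F=\pi^{-1}(x)$. For $a\in F$, let $\phi_a$ be the germ of the primitive of $\pi^*\alpha$ that vanishes at $a$. Consider the analytic set
\[
R=\{(a',b')\in P\times P:\pi(a')=\pi(b')\}.
\]
For $a,b\in F$, the function $\phi_a(a')-\phi_b(b')$ has zero differential on every submanifold of $R$ near $(a,b)$. By (F1), it takes only countably many values on a connected neighborhood of $(a,b)$ in $R$. It is therefore constant there, and
\begin{equation}\label{germs}
\phi_a(a')=\phi_b(b')\quad\text{for }(a',b')\in R\text{ near }(a,b).
\end{equation}

Taking $b=b'=a$ shows that $\phi_a$ vanishes on $F$ near $a$. The germs at neighboring points of $F$ are thus compatible. As $F$ is compact, they define a primitive $\tilde\phi$ on a neighborhood of $F$. By \eqref{germs} and compactness, $\tilde\phi$ is constant on the fibers of $\pi$ in a smaller neighborhood of $F$. Since $P$ is compact, this neighborhood contains $\pi^{-1}(U)$ for an open neighborhood $U$ of $x$ in $Z$. Hence $\tilde\phi=\phi\circ\pi$ on $\pi^{-1}(U)$ for a function $\phi$ on $U$, which is continuous because $\pi$ is a closed map.

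By (F1) and the constant rank theorem, $U$ is covered by countably many embedded submanifolds $S\subseteq U$ of $\R^k$ over which $\pi$ has an analytic section. On each of them $\phi$ is smooth and $d(\phi|_S)=\alpha|_S$. After refining the cover, we may assume that $\phi|_S$ is the restriction of a smooth function $\phi_S$ on $\R^k$.

Let $\sigma:[0,1]\to U$ be absolutely continuous, and define
\[
\zeta(t)=\phi(\sigma_t)-\int_0^t\alpha(\dot\sigma_s)\,ds,\qquad
\zeta_S(t)=\phi_S(\sigma_t)-\int_0^t\alpha(\dot\sigma_s)\,ds.
\]
These functions agree on $\sigma^{-1}(S)$. Almost every point of $\sigma^{-1}(S)$ is a non-isolated point of that set at which $\sigma$ is differentiable. At such a point $\dot\sigma_t$ is tangent to $S$. The absolutely continuous function $\zeta_S$ thus has zero derivative almost everywhere on $\sigma^{-1}(S)$, and maps this set to a null set.

There are countably many $S$, so $\zeta([0,1])$ is a null set. As $\zeta$ is continuous, it is constant.
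\end{proof}

\end{document}
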